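\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1.0in]{geometry}

\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{prop}{section}
\theoremstyle{definition}
\newtheorem{rmk}[prop]{Remark}

\renewcommand{\i}{\sqrt{-1}}
\newcommand{\del}{\partial}
\newcommand{\delb}{\bar{\partial}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar{\partial}}
\newcommand{\IP}[1]{\left\langle #1\right\rangle}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Un}{U}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Non-K\"ahler Calabi-Yau geometries over Fano manifolds]{Existence results for non-K\"ahler Calabi-Yau geometries over Fano manifolds}
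\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every Fano manifold $X$ is the base of a holomorphic submersion from a compact, irreducible, non-K\"ahler Bismut-Hermitian-Einstein manifold. No stability or symmetry of $X$ is required. The total space is diffeomorphic to the product of the anticanonical circle bundle with a compact Lie group depending only on $\dim X$. Furthermore, every K\"ahler metric of positive Ricci curvature on $X$ is a collapsed limit of Bismut-Hermitian-Einstein metrics on this one manifold.
\end{abstract}

\maketitle

\section{Introduction}

A Hermitian manifold $(M,g,J)$ with K\"ahler form $\omega$ is \emph{Bismut-Hermitian-Einstein} (BHE) if $dd^c\omega=0$ and the Ricci form $\rho_B$ of its Bismut connection vanishes. For K\"ahler metrics this is the Calabi-Yau condition. In general BHE metrics are stationary points of the pluriclosed flow \cite{ST}. When $M$ is compact they are steady generalized Ricci solitons \cite{GJS}: for $H=-d^c\omega$ and a function $f$, the soliton potential,
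\begin{equation}\label{eq:soliton}
\Rc-\tfrac14H^2+\nabla^2f=0,\qquad d^*H+i_{\nabla f}H=0 .
\end{equation}

The question behind the work of Apostolov-Barbaro-Lee-Streets \cite{ABLS} is whether compact non-K\"ahler solutions are plentiful, as the K\"ahler ones are by Yau's theorem \cite{Yau}, or rigid. The classical examples are Bismut-flat, and are covered by Lie groups \cite{Samelson,WYZ}. There are no other non-K\"ahler examples on surfaces \cite{GI} or among homogeneous metrics on C-spaces \cite{Barbaro1}, and parallel torsion allows only an additional K\"ahler factor \cite{BFG,BPT}. For threefolds the equation was reduced in \cite{ABLS} to a scalar equation for a transverse K\"ahler metric, which gave further rigidity. The same reduction has since produced non-flat threefolds, by explicit constructions \cite{ALL,PR} (cf. also \cite{CGMS}) and by gluing \cite{ALLR}. It is special to complex dimension three, and the problem of finding nontrivial solutions in higher dimensions is raised in \cite{Barbaro2}.

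Here we show that in high dimensions the solutions are plentiful: there is a family of them over every Fano manifold. Let $X$ be a Fano manifold or orbifold. By an \emph{anticanonical circle bundle} $\Sigma\to X$ we mean the unit circle bundle of a holomorphic orbifold line bundle $L_0$, where $c_1(X)=\iota\,c_1(L_0)$ for some $\iota>0$, and where we require $\Sigma$ to be smooth. If $X$ is smooth one can take $L_0=K_X^{-1}$, or its maximal root, in which case $\Sigma$ is simply connected. Given $n\geq1$, let $N$ be the even one of $n+1$, $n+2$, and set
\[
G_n=\SU(2)^{2N+1}\times\SU(3N+1).
\]

\begin{thm}\label{t:main}
Let $X$ be a Fano manifold or orbifold of complex dimension $n$ with an anticanonical circle bundle $\Sigma$, and fix a K\"ahler class on $X$. Then $M=\Sigma\times G_n$ admits non-K\"ahler BHE structures $(g_\tau,J_\tau)$, $0<\tau<\tau_0$, with the following properties.
\begin{enumerate}
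\item The projection $\pi:M\to X$ is a holomorphic Riemannian submersion onto a Hermitian metric $\omega_\tau$.
\item The restricted Bismut holonomy group is $\SU(n+2N+1)$, and the pair $(g_\tau,H_\tau)$ does not split as a product on the universal cover.
\item As $\tau\to0$ the diameters of the fibres of $\pi$ tend to zero, and $\omega_\tau$ converges smoothly to a K\"ahler metric of nonnegative Ricci curvature in the given class.
\end{enumerate}
\end{thm}

The construction has enough freedom to approximate any K\"ahler metric of positive Ricci curvature. We equip a compact BHE manifold with the probability measure proportional to $e^{-f}dV_g$.

\begin{thm}\label{t:dense}
Let $(X,\omega)$ be a compact K\"ahler manifold of complex dimension $n$ with positive Ricci curvature, and let $\Sigma$ be an anticanonical circle bundle. Then $(X,\omega)$, with its normalized volume, is the measured Gromov-Hausdorff limit of a sequence of BHE structures on the fixed smooth manifold $\Sigma\times G_n$.
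\end{thm}

The curvature hypothesis is sharp up to the borderline case. Indeed \eqref{eq:soliton} gives $\Rc+\nabla^2f\geq0$, so by \cite{LV,Sturm} a Riemannian manifold which arises as such a limit, with its normalized volume, has $\Rc\geq0$. We also obtain complex-analytic and topological consequences.

\begin{cor}\label{c:main}\
\begin{enumerate}
\item Let $X$ be a compact K\"ahler manifold whose first Chern class is positive, zero or negative. Then $X$ is the holomorphic image of a compact BHE manifold if and only if $c_1(X)$ is not negative.
\item For every Fano manifold $X$ there is a compact simply connected BHE manifold whose field of meromorphic functions is a purely transcendental extension of $\CC(X)$.
\item Let $\Sigma^{2n+1}$ be the link of an isolated weighted homogeneous hypersurface singularity whose degree is less than the sum of the weights. Then $\Sigma\times G_n$ admits BHE structures. In particular $\#l(S^2\times S^3)\times G_2$ does so for every $l\geq1$.
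\end{enumerate}
\end{cor}

\begin{rmk}\
\begin{enumerate}
\item The necessity in Corollary \ref{c:main}-(1) is the obstruction of Garcia-Fernandez-Jordan-Streets \cite{GJS}. What is new is the sufficiency.
\item The reduced equation for threefolds has obstructions of Futaki and Matsushima type \cite{ALL}. Theorem \ref{t:main} imposes no such condition on $X$, which may be K-unstable or have a nonreductive automorphism group.
\item The price is dimension. We have not tried to minimize $G_n$, and already $n=1$ gives complex dimension $33$. Our results say nothing about threefolds.
\item The limiting fibres of $\pi$ are BHE structures on $S^1\times G_n$ which have constant soliton potential and are not Bismut-flat (Remark \ref{r:fibre}). This should be compared with \cite[Corollary 1.2]{ABLS}.
\end{enumerate}
\end{rmk}

To prove Theorem \ref{t:main} we reverse the reduction of \cite{ABLS}, using a nonabelian structure group. BHE metrics on a principal bundle then come from a system of Hull-Strominger type on its base. This correspondence is known (see \cite{GGP,ABLS} for tori and \cite{GG,GGS} in general), and the difficulty is to solve the system. We take the base to be $X\times(\PP^1)^m$, and use a vector bundle built from the projection of $m$ fixed points of $\PP^N$ away from a point which moves with $x\in X$. The $\SU(2)$-equivariant reduction of Garc\'{\char16}a-Prada \cite{GP,AG} turns the system into vortex-type equations on $X$.

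We then make $X$ large compared with the spheres. In the limit the vortex equations become algebraic, as in \cite{GS}, and they ask that the $m$ projected points be balanced. What remains is to prescribe the Ricci form of a K\"ahler metric on $X$ to be a semipositive form of Weil-Petersson type, and this is solved by Yau's theorem. The same kind of limiting equation governs collapsing K\"ahler Calabi-Yau metrics \cite{Tosatti}, but there a Fano base forces singular fibres. Here the fibres vary in a compact family without degenerating. The limiting solution turns out to be nondegenerate for every $X$, so it can be perturbed to an exact one. (For perturbations of K\"ahler Ricci-flat metrics in the Hull-Strominger system see \cite{LY,CPY}.) Theorem \ref{t:dense} follows by choosing the map $X\to\PP^N$ at random.

\section{Dimension reduction}\label{s:red}

We use the conventions $\omega=g(J\cdot,\cdot)$, $dd^c=2\ddb$ and $\nabla^B=\nabla+\frac12g^{-1}H$. The trace $\Lambda_\omega$ is normalized so that $\Lambda_\omega\omega$ is the complex dimension. We write $\Theta$ for $\i$ times a Chern curvature. The form $\rho_B$ is $\i$ times the curvature induced by $\nabla^B$ on the anticanonical bundle, and for a volume form $\Omega$ we set $\rho(\Omega)=-\ddb\log\Omega$.

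In complex dimension $n\geq2$ the Lee form $\theta$ is defined by $d\omega^{n-1}=\theta\wedge\omega^{n-1}$. We recall the following standard identities (cf. \cite{IP,GRF}), in which $\{e_a\}$ is an orthonormal frame:
\begin{gather}
\theta(U)=-\tfrac12\sum_aH(e_a,Je_a,JU),\label{eq:lee}\\
\theta=df\quad\Longrightarrow\quad\rho_B=\rho(e^{-2f}\omega^n),\label{eq:confbal}\\
dH=0,\ \ \rho_B=0\quad\Longrightarrow\quad\Rc-\tfrac14H^2+\tfrac12L_{\theta^\sharp}g=0.\label{eq:ricci}
\end{gather}
On orbifolds all computations take place in uniformizing charts. Elliptic theory, Hodge theory, the Kodaira embedding theorem and Yau's theorem remain valid there (see \cite{BG}).

\subsection{Curvature identities for principal bundles}

Let $K$ be a compact connected Lie group of even dimension, with an invariant inner product $\IP{\,,}$ on its Lie algebra $\mathfrak k$. Choose a Cartan subalgebra $\mathfrak t$, an orthogonal complex structure on $\mathfrak t$, and a system of positive roots, whose root spaces span $\mathfrak n$. The subalgebra $\mathfrak k^{0,1}=\mathfrak t^{0,1}\oplus\mathfrak n$ defines an orthogonal complex structure $J_{\mathfrak k}$ on $\mathfrak k$ \cite{Samelson}.

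Let $(Y,g_Y,J_Y)$ be a Hermitian manifold of complex dimension $n_Y\geq2$. Let $P\to Y$ be a principal $K$-bundle with a connection $A$ whose curvature $F$ has type $(1,1)$. Using $A$ to write $TP=TY\oplus\mathfrak k$, we set
\[
g=g_Y\oplus\IP{\,,},\qquad J=J_Y\oplus J_{\mathfrak k}.
\]
We identify vector fields $U,U'$ on $Y$ with their horizontal lifts, and elements $\alpha,\beta\in\mathfrak k$ with their fundamental vector fields. Define $F_\alpha\in\mathfrak u(TY)$ by $g_Y(F_\alpha U,U')=\IP{\alpha,F(U,U')}$. The next two statements are a form of the known correspondence mentioned above. We include proofs in order to fix the signs.

\begin{lemma}\label{l:bismut}
The structure $J$ is integrable, and the Bismut connection of $(g,J)$ is
\begin{equation}\label{eq:conn}
\nabla^B_UU'=\nabla^{B,Y}_UU',\qquad\nabla^B_\alpha U=F_\alpha U,\qquad\nabla^B\beta=0 .
\end{equation}
Moreover $dH=-dd^c\omega_Y+\IP{F\wedge F}$ and $\rho_B=\rho_B^Y-d\IP{A,\Lambda_{\omega_Y}F}$.
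\end{lemma}

\begin{proof}
The $(1,0)$-forms of $J$ are spanned by those of $Y$ and by the forms $\ell(A)$, where $\ell$ annihilates $\mathfrak k^{0,1}$. The form $d\ell(A)=\ell(F)-\frac12\ell([A\wedge A])$ has no $(0,2)$-part, so $J$ is integrable.

The connection \eqref{eq:conn} preserves $g$ and $J$. The vertical part of $[U,U']$ is $-F(U,U')$, and $[\alpha,U]=0$. Hence its torsion is
\[
T(U,U')=T^Y(U,U')+F(U,U'),\qquad T(\alpha,U)=F_\alpha U,\qquad T(\alpha,\beta)=-[\alpha,\beta].
\]
This is totally skew, and corresponds to the three-form
\begin{equation}\label{eq:H}
H=H_Y+\IP{A\wedge F}-\tfrac16\IP{A\wedge[A\wedge A]}.
\end{equation}
So \eqref{eq:conn} is the Bismut connection, and the Chern-Simons identity gives $dH$. The connection induced on the anticanonical bundle differs from the one pulled back from $Y$ by $\tr_\CC F_A=\i\IP{A,\Lambda_{\omega_Y}F}$, which gives $\rho_B$.
\end{proof}

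\begin{prop}\label{p:lift}
Suppose that for a central element $z\in\mathfrak k$ and a function $f$ on $Y$,
\begin{equation}\label{eq:HS}
\begin{aligned}
\Lambda_{\omega_Y}F&=z,&\qquad dd^c\omega_Y&=\IP{F\wedge F},\\
d\big(e^{-f}\omega_Y^{n_Y-1}\big)&=0,&\rho\big(e^{-2f}\omega_Y^{n_Y}\big)&=\IP{z,F}.
\end{aligned}
\end{equation}
Then $(P,g,J)$ is BHE. If $Y$ is compact, its soliton potential is $f$, up to a constant.
\end{prop}

\begin{proof}
As $z$ is central, $d\IP{A,z}=\IP{z,F}$. Thus Lemma \ref{l:bismut} and \eqref{eq:confbal} give $dH=0$ and $\rho_B=0$. By \eqref{eq:lee} and \eqref{eq:H}, the form $\theta-df$ vanishes on horizontal vectors and is constant on each fundamental vector field. It is therefore Bismut-parallel, and so dual to a Killing field. Now \eqref{eq:ricci} gives the first equation of \eqref{eq:soliton}, which determines $f$ up to a constant.
\end{proof}

By \eqref{eq:conn}, the Bismut holonomy algebra $\mathfrak h_p$ at a point $p$ over $y\in Y$ lies in $\mathfrak u(T_yY)$. The following lemma will let us compute it.

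\begin{lemma}\label{l:hol}
If $\mathfrak s\subset\mathfrak k$ is a simple subalgebra with $\dim\mathfrak s>n_Y^2$, then $F_\alpha\in\mathfrak h_p$ for all $\alpha\in\mathfrak s$.
\end{lemma}

\begin{proof}
The flow of $\alpha\in\mathfrak k$ preserves $g$, $H$ and horizontal lifts. So $\mathfrak h_{p\exp t\alpha}=\mathfrak h_p$ inside $\mathfrak u(T_yY)$. The equivariance of $F$ says that the derivative of $F_\beta$ along $\alpha$ is $F_{[\alpha,\beta]}$. In particular $F_\alpha$ is constant along $p\exp t\alpha$, and parallel transport along this curve is $\exp(-tF_\alpha)$. Hence $F_\alpha$ lies in the normalizer $\mathfrak N$ of $\mathfrak h_p$ in $\mathfrak u(T_yY)$. From \eqref{eq:conn} we also get
\[
R^B(\alpha,\beta)=[F_\alpha,F_\beta]+F_{[\alpha,\beta]}\in\mathfrak h_p .
\]
Thus $\alpha\mapsto-F_\alpha$ is a Lie algebra homomorphism $\mathfrak k\to\mathfrak N/\mathfrak h_p$. The target has dimension at most $n_Y^2$, so the homomorphism vanishes on $\mathfrak s$.
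\end{proof}

\subsection{Invariant geometry}\label{ss:inv}

Fix an even integer $N\geq2$ and put $m=2N+1$. Choose vectors $a_1,\dots,a_m\in\CC^{N+1}$, any $N+1$ of which are linearly independent. They define holomorphic sections $\phi_j$ of the quotient bundle $Q=\CC^{N+1}/\mathcal O(-1)$ over $\PP^N$. These sections have no zeros on
\[
\mathcal U=\PP^N\setminus\{[a_1],\dots,[a_m]\}.
\]
Until the end of \S\ref{s:adiabatic} we assume that $X$ is a compact connected K\"ahler orbifold of dimension $n$, with a nonconstant holomorphic map $\Phi:X\to\mathcal U$ such that
\begin{equation}\label{eq:standing}
c_1(X)=\lambda\,c_1(L),\qquad L:=\Phi^*\mathcal O(1),\qquad0<\lambda<1 .
\end{equation}
Let $W=\Phi^*Q$, with sections again denoted $\phi_j$. The sequence $0\to L^{-1}\to\CC^{N+1}\to W\to0$ gives
\begin{equation}\label{eq:euler}
\det W=L,\qquad\mathrm{ch}_2(W)+\mathrm{ch}_2(L)=0 .
\end{equation}

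Let $Y=X\times(\PP^1)^m$. Denote by $T_j$ the tangent bundle of the $j$-th sphere, and by $\sigma_j$ the area form of curvature one on that sphere. Locally $\sigma_j=\i\,\zeta_j\wedge\bar\zeta_j$ for a $(1,0)$-form $\zeta_j$. The metric $h_j=|\zeta_j|^2$ on $T_j$ has curvature $\sigma_j$, and $\bar\zeta_j\otimes\zeta_j$ is a globally defined parallel $(0,1)$-form with values in $T_j^*$. We define a holomorphic bundle of rank $N+m$ on $Y$ by
\[
E=W\oplus T_1\oplus\dots\oplus T_m,\qquad\delb_E=\delb+B,\qquad B=\sum_j\phi_j\otimes\bar\zeta_j\otimes\zeta_j .
\]
It is an extension of $\bigoplus T_j$ by $W$, so that $\det E=L\otimes T_1\otimes\dots\otimes T_m$.

Let $h$ be a Hermitian metric on $W$ and let $v_1,\dots,v_m$ be real functions on $X$. We give $E$ the metric $h\oplus\bigoplus e^{-v_j}h_j$, and set
\[
\varphi_j=e^{v_j/2}\phi_j,\qquad p_j=|\varphi_j|_h^2,\qquad\vartheta_j=e^{v_j/2}(\del_h\phi_j+\del v_j\otimes\phi_j).
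\]
Let $\vartheta_{ja}$ be the components of $\vartheta_j$ in a unitary frame of $W$, and put $\kappa_j=\i\sum_a\vartheta_{ja}\wedge\bar\vartheta_{ja}\geq0$. The Bochner formula for the holomorphic section $\phi_j$ of $(W,e^{v_j}h)$ reads
\begin{equation}\label{eq:bochner}
\ddb p_j=\kappa_j-\varphi_j^*\Theta_h\varphi_j+p_j\ddb v_j .
\end{equation}

\begin{lemma}\label{l:curv}
In unitary frames the blocks of $\Theta_E$ are, for $j\neq l$,
\begin{align*}
\Theta_{WW}&=\Theta_h+\sum_j\varphi_j\varphi_j^*\,\sigma_j,&\Theta_{Wj}&=\i\,\vartheta_j\wedge\bar\zeta_j=\Theta_{jW}^*,\\
\Theta_{jj}&=\ddb v_j+(1-p_j)\sigma_j,&\Theta_{jl}&=-\i\,(\varphi_j^*\varphi_l)\,\zeta_j\wedge\bar\zeta_l .
\end{align*}
Consequently
\begin{equation}\label{eq:ch2}
\tr\Theta_E^2=\tr\Theta_h^2+\sum_j(\ddb v_j)^2+\sum_jdd^c(v_j-p_j)\wedge\sigma_j .
\end{equation}
\end{lemma}

\begin{proof}
The Chern connection of $E$ is $D+B-B^*$, where $D$ is the direct sum connection. Its curvature is $D^2+DB-DB^*-B\wedge B^*-B^*\wedge B$. Since $B$ maps the unit frame of $T_j$ to $\varphi_j\bar\zeta_j$, the blocks are as stated. Using $\sigma_j^2=0$ we compute
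\begin{align*}
\tr\Theta_{WW}^2&=\tr\Theta_h^2+2\sum_j\varphi_j^*\Theta_h\varphi_j\wedge\sigma_j+\sum_{j\neq l}|\varphi_j^*\varphi_l|^2\sigma_j\wedge\sigma_l,\\
\Theta_{jj}^2&=(\ddb v_j)^2+2(1-p_j)\ddb v_j\wedge\sigma_j,\\
\Theta_{jl}\wedge\Theta_{lj}&=-|\varphi_j^*\varphi_l|^2\sigma_j\wedge\sigma_l,\\
2\tr(\Theta_{Wj}\wedge\Theta_{jW})&=-2\kappa_j\wedge\sigma_j .
\end{align*}
In the sum the terms $\sigma_j\wedge\sigma_l$ cancel. By \eqref{eq:bochner} the coefficient of $\sigma_j$ is $2\ddb(v_j-p_j)$.
\end{proof}

\subsection{Reduction of the BHE equation}

For small $\tau\geq0$ define positive constants $\mu,\nu,q$, depending smoothly on $\tau$, by
\begin{equation}\label{eq:const}
\mu+\tau=\lambda,\qquad m\nu+\tau=(N+m)\mu,\qquad q\nu+\mu=1 .
\end{equation}
The positivity of $q$ is where we need $\lambda<1$. Our unknowns are a Hermitian metric $\omega$ on $X$, the data $h,v_j$ above, and further functions $u_1,\dots,u_m$ on $X$. They determine functions $r_j$ and a metric $h_L$ on $L$ by
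\[
r_j=qu_j+v_j-p_j,\qquad h_L=e^{\sum_j(u_j-v_j)}\det h .
\]
We require $r_j>0$, and write $\Theta_L$ for the curvature of $h_L$. By \eqref{eq:standing} and the $\del\delb$-lemma we can fix a metric $h_*$ on $L$ and a volume form $\Omega_*$ with $\rho(\Omega_*)=\lambda\Theta_{h_*}$. Set
\begin{gather*}
\Omega=(h_L/h_*)^\lambda\prod_j\big(r_je^{-u_j}\big)\,\Omega_*,\qquad b=(\Omega/\omega^n)^{1/2},\\
\Psi=\tr\Theta_h^2+\Theta_L^2+\sum_j\Big((\ddb v_j)^2+q(\ddb u_j)^2\Big).
\end{gather*}
By \eqref{eq:euler} the form $\Psi$ is always exact. We also have
\begin{equation}\label{eq:rhoOmega}
\rho\big(\Omega/r_1\cdots r_m\big)=\lambda\Theta_L+\sum_j\ddb u_j .
\end{equation}
The reduced system is
\begin{subequations}\label{eq:sys}
\begin{align}
\tau\Lambda_\omega\Theta_h+\sum_jr_j^{-1}\varphi_j\varphi_j^*-\mu I&=0,\label{eq:a}\\
\tau\Lambda_\omega\ddb v_j+r_j^{-1}(1-p_j)-\mu&=0,\label{eq:b}\\
\tau\Lambda_\omega\ddb u_j+r_j^{-1}-\nu&=0,\label{eq:c}\\
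\Lambda_\omega\Theta_L-1&=0,\label{eq:d}\\
dd^c\omega-\tau\Psi&=0,\label{eq:e}\\
d(b\,\omega^{n-1})&=0.\label{eq:f}
\end{align}
\end{subequations}

To describe the total space, consider the group
\[
K=\{(a,t_0,\dots,t_m)\in\Un(N+m)\times\Un(1)^{m+1}:\det a=t_0\cdots t_m\}\cong\Un(N+m)\times\Un(1)^m .
\]
It has even dimension because $N$ is even. We give $\mathfrak k$ the inner product with quadratic form $-\tr a^2-t_0^2-q\sum_{j\geq1}t_j^2$. Take second copies $T_j'$ of the $T_j$, with metrics $e^{-u_j}h_j$ and curvatures $\Theta_j'=\sigma_j+\ddb u_j$. By the definition of $h_L$, the holomorphic isomorphism $\det E=L\otimes\bigotimes T_j'$ is an isometry. The unitary frames of $E,L,T_1',\dots,T_m'$ compatible with it form a principal $K$-bundle $P\to Y$, and the Chern connections define a connection $A$ on $P$.

\begin{prop}\label{p:reduce}
Let $(\omega,h,v,u)$ solve \eqref{eq:sys} with $\tau>0$. Then $A$ and
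\[
\omega_Y=\tau^{-1}\omega+\sum_jr_j\sigma_j,\qquad e^{-f}=b/r_1\cdots r_m
\]
solve \eqref{eq:HS}. In particular $P$ is BHE, with soliton potential $f$.
\end{prop}

\begin{proof}
The off-diagonal blocks in Lemma \ref{l:curv} are primitive for $\omega_Y$. So \eqref{eq:a}--\eqref{eq:d} say that the $\omega_Y$-traces of $\Theta_E$, $\Theta_L$ and $\Theta_j'$ are $\mu I$, $\tau$ and $\nu$. This is the first equation of \eqref{eq:HS}, with $z=-\i(\mu I,\tau,\nu,\dots,\nu)$. Next, \eqref{eq:ch2} and \eqref{eq:e} give
\[
\IP{F\wedge F}=\tr\Theta_E^2+\Theta_L^2+q\sum_j(\Theta_j')^2=\Psi+\sum_jdd^cr_j\wedge\sigma_j=dd^c\omega_Y .
\]
The form $e^{-f}\omega_Y^{n+m-1}$ is the sum of a constant multiple of $b\,\omega^{n-1}\wedge\sigma_1\wedge\dots\wedge\sigma_m$ and of terms which are products of a top degree form on $X$ with $m-1$ of the $\sigma_j$. It is therefore closed by \eqref{eq:f}.

Finally, $e^{-2f}\omega_Y^{n+m}$ is a constant multiple of $(\Omega/r_1\cdots r_m)\wedge\sigma_1\wedge\dots\wedge\sigma_m$. By \eqref{eq:rhoOmega} its Ricci form is $\lambda\Theta_L+\sum\Theta_j'$. On the other hand $\tr\Theta_E=\Theta_L+\sum\Theta_j'$, and so \eqref{eq:const} gives
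\[
\IP{z,F}=\mu\tr\Theta_E+\tau\Theta_L+q\nu\sum_j\Theta_j'=\lambda\Theta_L+\sum_j\Theta_j' .\qedhere
\]
\end{proof}

\section{The adiabatic limit}\label{s:adiabatic}

In this section we solve \eqref{eq:sys}, first for $\tau=0$ and then for small $\tau>0$.

\subsection{The limiting solution}

The following lemma is an instance of the Kempf-Ness theorem \cite{KN}.

\begin{lemma}\label{l:balanced}\
\begin{enumerate}
\item For $y\in\mathcal U$, there is no nontrivial direct sum decomposition of $Q_y$ such that each $\phi_j(y)$ lies in one of the summands.
\item There is a smooth Hermitian metric $h_Q$ on $Q|_{\mathcal U}$ such that $\sum_j|\phi_j|^{-2}\phi_j\phi_j^*=\frac mNI$.
\end{enumerate}
\end{lemma}

\begin{proof}
A subspace of $Q_y$ of dimension $l$, with $0<l<N$, lifts to a subspace of $\CC^{N+1}$ of dimension $l+1$. So the number of $\phi_j(y)$ which it contains is at most
\begin{equation}\label{eq:stable}
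l+1<ml/N .
\end{equation}
Adding these inequalities over the summands of a decomposition as in (1) would give $m<m$.

For (2), consider the function $\sum_j\log|\phi_j(y)|_h^2$ on the space of metrics on $Q_y$ with the standard determinant. Take a geodesic $h(e^{ts}\cdot,\cdot)$, where $s\neq0$ is trace-free and Hermitian. The second derivative of the $j$-th term is the variance of $s$ in the direction $\phi_j$, which is positive unless $\phi_j$ is an eigenvector. By (1) the function therefore has positive definite Hessian. Let $s_1\leq\dots\leq s_N$ be the eigenvalues of $s$, and let $m_l$ be the number of $\phi_j$ in the span of the first $l$ eigenvectors. By \eqref{eq:stable} the slope as $t\to\infty$ is
\[
ms_N-\sum_{l<N}m_l(s_{l+1}-s_l)>ms_N-\frac mN\sum_{l<N}l(s_{l+1}-s_l)=\frac mN\tr s=0 .
\]
So the function is proper and has a unique, nondegenerate minimum. This minimum depends smoothly on $y$ by the implicit function theorem. The vanishing of the first variation is the identity in (2).
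\end{proof}

Let $\chi$ be the curvature of the metric $\det h_Q\cdot\prod_j|\phi_j|^{-2N/m}$ on $\mathcal O(1)|_{\mathcal U}$, that is,
\[
\chi=\tr\Theta_{h_Q}+\frac Nm\sum_j\ddb\log|\phi_j|^2_{h_Q}.
\]
Then $\lambda\Phi^*\chi$ represents $2\pi c_1(X)$. By Yau's theorem \cite{Yau}, each K\"ahler class on $X$ contains a unique K\"ahler metric $\omega_0$ with
\begin{equation}\label{eq:yau}
\rho(\omega_0^n)=\lambda\,\Phi^*\chi .
\end{equation}
As $\Phi$ is nonconstant, $L$ has positive degree. We rescale $\omega_0$ so that the mean value of $\Lambda_{\omega_0}\Theta_L$, which does not depend on $h_L$, is $1$.

\begin{prop}\label{p:limit}
There are smooth data $(h^0,v^0,u^0)$ which, together with $\omega_0$, solve \eqref{eq:sys} for $\tau=0$. For these data, $\rho(\omega_0^n)$ is a positive multiple of $\sum_j\kappa_j$. In particular it is semipositive.
\end{prop}

\begin{proof}
Let $\nu_0,q_0$ be the values of $\nu,q$ at $\tau=0$, and let $p=N/(N+m)$. Then
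\begin{equation}\label{eq:const0}
\nu_0(1-p)=\lambda,\qquad\nu_0p=\lambda N/m,\qquad q_0\nu_0=1-\lambda .
\end{equation}
For a function $\psi$ on $X$ put
\[
h=e^{-\psi}\Phi^*h_Q,\qquad v_j=\log\big(p/|\phi_j|_h^2\big),\qquad u_j=q_0^{-1}\big(\nu_0^{-1}+p-v_j\big).
\]
Then $p_j=p$ and $r_j=\nu_0^{-1}$, and \eqref{eq:a}--\eqref{eq:c} hold by Lemma \ref{l:balanced}-(2). From \eqref{eq:rhoOmega} and \eqref{eq:const0},
\[
\rho(\Omega)=\lambda\tr\Theta_h+\sum_j\ddb\big(\lambda v_j+(1-\lambda)u_j\big)=\lambda\tr\Theta_h-\nu_0p\sum_j\ddb v_j .
\]
The right side equals $\lambda\Phi^*\chi$ for every $\psi$. By \eqref{eq:bochner} and \eqref{eq:a} it also equals $\nu_0\sum\kappa_j$. Thus \eqref{eq:yau} shows that $b$ is constant, and \eqref{eq:e}, \eqref{eq:f} hold since $\omega_0$ is K\"ahler. Finally, $\psi$ contributes $(N+m+m/q_0)\ddb\psi$ to $\Theta_L$. By our normalization of $\omega_0$ we can choose $\psi$ so that \eqref{eq:d} holds.
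\end{proof}

From now on we scale $\Omega_*$ so that $b=1$ for this solution.

\subsection{Linear estimates}

Let $\mathcal E=\mathrm{Herm}(W,h^0)\oplus\RR^m\oplus\RR^m$, with the connection $\nabla$ induced by $h^0$. A section $\eta=(s,\dot v,\dot u)$ of $\mathcal E$ determines the data
\[
h=h^0(e^{-s}\cdot,\cdot),\qquad v=v^0+\dot v,\qquad u=u^0+\dot u .
\]
We use the metric $|\eta|^2=\tr s^2+|\dot v|^2+q_0|\dot u|^2$ and the parallel section
\[
\mathbf e=\big(I;\,1,\dots,1;\,-q_0^{-1},\dots,-q_0^{-1}\big).
\]
Let $\mathcal E_0=\mathbf e^\perp$, with orthogonal projection $\Pi:\mathcal E\to\mathcal E_0$. Note that
\begin{equation}\label{eq:hL}
\IP{\eta,\mathbf e}=\tr s+\sum_j(\dot v_j-\dot u_j),\qquad h_L=e^{-\IP{\eta,\mathbf e}}h_L^0 .
\end{equation}
Conjugating the left side of \eqref{eq:a} by the isometry $e^{-s/2}:(W,h)\to(W,h^0)$ makes it $h^0$-Hermitian. Together with the left sides of \eqref{eq:b} and \eqref{eq:c} it then forms a section $\mathcal M_\tau(\omega,\eta)$ of $\mathcal E$. By \eqref{eq:const},
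\begin{equation}\label{eq:trace}
\IP{\mathcal M_\tau,\mathbf e}=\tau(\Lambda_\omega\Theta_L-1).
\end{equation}
For $\tau=0$ the map $\mathcal M_0$ involves neither $\omega$ nor derivatives of $\eta$. We denote its derivative at $\eta=0$ by $-\mathcal A$, so that $\mathcal A$ is an endomorphism of $\mathcal E$. The next lemma is the reason that no obstruction appears.

\begin{lemma}\label{l:alg}\
\begin{enumerate}
\item One has $\mathcal A\mathbf e=0$ and $\mathcal A(\mathcal E)\subset\mathcal E_0$, and $\IP{\mathcal A\xi,\xi}>0$ for all nonzero $\xi\in\mathcal E_0$.
\item For $\tau=0$, the derivative of $\Omega$ with respect to $\eta$ vanishes at $\eta=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Moving in the direction $\mathbf e$ changes none of $\varphi_j\varphi_j^*$, $p_j$, $r_j$, so $\mathcal A\mathbf e=0$. The inclusion follows from \eqref{eq:trace}. After conjugation, $\varphi_j$ is replaced by $e^{v_j/2}e^{-s/2}\phi_j$ and adjoints are taken with respect to $h^0$. The variations in the direction $\eta$ are then
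\[
\dot\varphi_j=\tfrac12(\dot v_j-s)\varphi_j,\qquad\dot p_j=\varphi_j^*(\dot v_j-s)\varphi_j,\qquad\dot r_j=\varphi_j^*s\varphi_j+(1-p)\dot v_j+q_0\dot u_j .
\]
Separating the variation of $r_j^{-1}$ from the other terms, we find
\begin{align*}
\IP{\mathcal A\eta,\eta}&=\nu_0^2\sum_j\dot r_j\big(\varphi_j^*s\varphi_j+(1-p)\dot v_j+q_0\dot u_j\big)-\nu_0\sum_j\big(2\,\mathrm{Re}\,\varphi_j^*s\dot\varphi_j-\dot v_j\dot p_j\big)\\
&=\nu_0^2\sum_j\dot r_j^2+\nu_0\sum_j|(s-\dot v_j)\varphi_j|^2 .
\end{align*}
If this vanishes, each $\varphi_j$ is an eigenvector of $s$ with eigenvalue $\dot v_j$. By Lemma \ref{l:balanced}-(1), $s=tI$ and $\dot v_j=t$ for some $t\in\RR$. Then $\dot r_j=0$ gives $\eta=t\mathbf e$. This proves (1).

For (2), the variation of $\log\Omega$ is $-\lambda\IP{\eta,\mathbf e}+\sum_j(\nu_0\dot r_j-\dot u_j)$. By \eqref{eq:a} and \eqref{eq:const0},
\[
\nu_0\sum_j\dot r_j=\lambda\tr s+\lambda\sum_j\dot v_j+(1-\lambda)\sum_j\dot u_j ,
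\]
so the variation is zero.
\end{proof}

We write $\|\cdot\|_k$ for the norm of the Sobolev space $L^2_k$. Norms, adjoints and the Hodge star are those of $\omega_0$. All constants $C$ below are independent of $\tau$.

\begin{lemma}\label{l:linear}
For $0<\tau\leq1$ and even $k\geq0$, the operator $\mathcal P_\tau=\frac\tau2\nabla^*\nabla+\mathcal A$ is an isomorphism $L^2_{k+2}(\mathcal E_0)\to L^2_k(\mathcal E_0)$, and
\[
\|\xi\|_k+\tau\|\xi\|_{k+2}\leq C\|\mathcal P_\tau\xi\|_k .
\]
\end{lemma}

\begin{proof}
Pairing $\mathcal P_\tau\xi$ with $\xi$ and using Lemma \ref{l:alg} gives $\|\xi\|_0\leq C\|\mathcal P_\tau\xi\|_0$. It follows that $\tau\|\nabla^*\nabla\xi\|_0\leq C\|\mathcal P_\tau\xi\|_0$, and the elliptic estimate gives the case $k=0$. For $k>0$ apply this case to $S\xi$, where $S=(1+\nabla^*\nabla)^{k/2}$. Since $S$ has scalar principal symbol, the commutator $[S,\mathcal P_\tau]=[S,\mathcal A]$ has order at most $k-1$. It is also independent of $\tau$. Hence
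\[
\|\xi\|_k+\tau\|\xi\|_{k+2}\leq C\big(\|\mathcal P_\tau\xi\|_k+\|\xi\|_{k-1}\big),
\]
and the last term is removed by interpolation and the case $k=0$. The operator is injective and has index zero, so it is invertible.
\end{proof}

\subsection{Perturbation to an exact solution}

\begin{prop}\label{p:exist}
For all small $\tau>0$ the system \eqref{eq:sys} has a smooth solution with $\omega>0$ and $r_j>0$. These solutions converge smoothly to $(\omega_0,h^0,v^0,u^0)$ as $\tau\to0$.
\end{prop}

\begin{proof}
\textbf{Step 1: the map.} Fix an even integer $k>n+4$. Let $\mathcal X_\tau$ be the space of tuples $x=(\gamma,c,\psi,\xi)$, where $\gamma$ is a coexact real one-form, $c\in\RR$, $\psi$ is a function of mean zero and $\xi$ is a section of $\mathcal E_0$, completed in the norm
\[
\|x\|=\|\gamma\|_{k+1}+|c|+\|\psi\|_{k+2}+\|\xi\|_k+\tau\|\xi\|_{k+2}.
\]
Let $\mathcal G=(dd^c)^*\Delta_d^{-2}$, where $\Delta_d^{-1}$ is the Green operator of the Hodge Laplacian. This operator has order $-2$. By the K\"ahler identities, $dd^c\mathcal G$ is the identity on exact $(2,2)$-forms. To $x$ we associate
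\[
\eta=\xi+\psi\,\mathbf e,\qquad\omega=(1+c)\omega_0+(d\gamma)^{1,1}+\tau\,\mathcal G\Psi(\eta).
\]
As $\Psi(\eta)$ is exact, \eqref{eq:e} holds identically. For $\tau$ small and $x$ in a ball of small radius independent of $\tau$, we have $\omega>0$ and $r_j>0$. On this ball define
\[
\mathcal F_\tau(x)=\big(\mathcal B,\ \Lambda_\omega\Theta_L-1,\ \Pi\mathcal M_\tau(\omega,\eta)\big),\qquad\mathcal B=-2\,d^*{*}\Big(\frac{b\,\omega^{n-1}}{(n-1)!}\Big).
\]
The target $\mathcal Y$ is the sum of the space of coexact one-forms of class $L^2_{k-1}$, of $L^2_k(X)$ and of $L^2_k(\mathcal E_0)$. By \eqref{eq:trace}, a zero of $\mathcal F_\tau$ solves all of \eqref{eq:sys}.

\smallskip
\textbf{Step 2: uniform bounds.} Interpolation gives $\tau\|\xi\|_{k+1}^2\leq C\|\xi\|_k\cdot\tau\|\xi\|_{k+2}$. So the linear maps sending $x$ to
\begin{equation}\label{eq:jets}
\eta,\qquad\sqrt\tau\,\nabla\eta,\qquad\tau\nabla^2\eta
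\end{equation}
are uniformly bounded from $\mathcal X_\tau$ to $L^2_k$. The spaces $L^2_{k-2}$ and $L^2_k$ are algebras on which smooth functions act smoothly. Hence $\Psi(\eta)\in L^2_{k-2}$, and therefore $\omega,b\in L^2_k$, are smooth functions of $x$ with uniformly bounded derivatives. By \eqref{eq:hL},
\[
\Theta_L=\Theta_L^0+|\mathbf e|^2\,\ddb\psi\in L^2_k
\]
does not involve $\xi$. The curvature $\Theta_h$ is a sum of terms which are of order zero in $\eta$, linear or quadratic in $\nabla\eta$, or linear in $\nabla^2\eta$, with coefficients depending smoothly on $\eta$. Thus $\mathcal M_\tau$ is a smooth pointwise function of $\sqrt\tau$, $\omega$ and the quantities \eqref{eq:jets}. It follows that $\mathcal F_\tau$ is smooth, and that
\begin{equation}\label{eq:bounds}
\|D^2\mathcal F_\tau\|\leq C\ \text{ on the ball},\qquad\|\mathcal F_\tau(0)\|\leq C\tau .
\end{equation}
The second bound holds because at $x=0$ all quantities differ from those of Proposition \ref{p:limit} by $O(\tau)$ in every $C^l$ norm.

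\smallskip
\textbf{Step 3: the linearization.} We claim that $\|D\mathcal F_\tau(0)-\mathcal D_\tau\|\leq C\tau$ as operators $\mathcal X_\tau\to\mathcal Y$, where
\[
\mathcal D_\tau(\gamma,c,\psi,\xi)=\Big(d^*d\gamma,\ \ |\mathbf e|^2\Lambda_{\omega_0}\ddb\psi-c-\IP{d\gamma,\Theta_L^0},\ \ -\mathcal P_\tau\xi\Big).
\]
Up to errors bounded by $C\tau\|x\|$ in $L^2_k$, the variation of $\omega$ is $\dot\omega=c\,\omega_0+(d\gamma)^{1,1}$, and the variation of $\Omega$ is zero by Lemma \ref{l:alg}-(2). With $\Omega$ fixed and $\Lambda=\Lambda_{\omega_0}$, the variation of $*(b\,\omega^{n-1})/(n-1)!$ is $\frac12(\Lambda\dot\omega)\omega_0-\dot\omega$. The term $c\,\omega_0$ contributes a coclosed form. For $n\geq2$ the form
\[
{*}\Big(d\gamma\wedge\frac{\omega_0^{n-2}}{(n-2)!}\Big)=(\Lambda d\gamma)\,\omega_0-2(d\gamma)^{1,1}+d\gamma
\]
is coclosed, and for $n=1$ the right side is zero. So the variation of $\mathcal B$ is $d^*d\gamma$. The second component of $\mathcal D_\tau$ is immediate from $\Lambda\Theta_L^0=1$.

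In the third component, the terms without derivatives contribute $-\mathcal A\eta=-\mathcal A\xi$, up to $C\tau\|x\|$. The remaining terms carry a factor $\tau$. On the K\"ahler manifold $(X,\omega_0)$ the variation of $(\Lambda\Theta_h,\Lambda\ddb v,\Lambda\ddb u)$ is $-\frac12\nabla^*\nabla\eta$ plus terms of order zero. These terms therefore contribute $-\frac\tau2\nabla^*\nabla\xi$, with an error at most
\[
C\tau\big(\|\eta\|_k+\|\dot\omega\|_k\big)+C\tau^2\|\eta\|_{k+2}\leq C\tau\|x\| .
\]
The term in $\tau^2$ arises because $\omega=\omega_0+O(\tau)$ at $x=0$. This proves the claim.

\smallskip
\textbf{Step 4: existence.} The operator $\mathcal D_\tau$ is triangular. The map $d^*d$ is invertible on coexact forms, and $(c,\psi)\mapsto|\mathbf e|^2\Lambda\ddb\psi-c$ is an isomorphism onto $L^2_k(X)$. By Lemma \ref{l:linear}, $\mathcal D_\tau^{-1}$ is therefore uniformly bounded. By Step 3 and \eqref{eq:bounds}, for small $\tau$ the map $x\mapsto x-\mathcal D_\tau^{-1}\mathcal F_\tau(x)$ is a contraction of a ball whose radius is independent of $\tau$. So $\mathcal F_\tau$ has a unique zero $x_\tau$ in this ball, and $\|x_\tau\|\leq C\tau$.

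\smallskip
\textbf{Step 5: regularity.} Fix $\tau$ and $\delta\in(0,1)$. By Sobolev embedding $\gamma$, $\omega$ and $\eta$ are of class $C^{2,\delta}$. Suppose that $\gamma\in C^{l+1,\delta}$ and $\omega\in C^{l,\delta}$ for some $l\geq1$. In a holomorphic frame of $W$, equations \eqref{eq:a}--\eqref{eq:c} form a semilinear elliptic system with principal part $\tau\Lambda_\omega\ddb$. Schauder theory gives $\eta\in C^{l+2,\delta}$, and then $\Omega,\mathcal G\Psi\in C^{l+2,\delta}$. The equation $\mathcal B+dd^*\gamma=0$ is a quasilinear second order system for $\gamma$. Its principal part is close to that of the Hodge Laplacian, and its coefficients and lower order terms lie in $C^{l,\delta}$. Hence $\gamma\in C^{l+2,\delta}$ and $\omega\in C^{l+1,\delta}$. By induction the solution is smooth.

Finally, by uniqueness, the solution obtained with a larger value of $k$ coincides with $x_\tau$ once $\tau$ is small enough. This gives convergence in every $C^l$.
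\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

Let $X$, $L_0$, $\Sigma$ and $N$ be as in the introduction. Since $N>n$, we can fix a linear subspace $\PP^n\subset\mathcal U$. Choose $k>\iota$ so that $L_0^k$ is a very ample line bundle on the variety underlying $X$. Any $n+1$ sections of $L_0^k$ without common zeros define a map $\Phi:X\to\PP^n\subset\mathcal U$, and \eqref{eq:standing} holds with $L=L_0^k$ and $\lambda=\iota/k$. Propositions \ref{p:exist} and \ref{p:reduce} now give BHE structures on $P$ for all small $\tau>0$. It remains to identify their topology and holonomy.

\subsection{The total space}

\begin{lemma}\label{l:top}
There is a finite orbifold covering $M\to P$ and a diffeomorphism $M\cong\Sigma\times G_n$ commuting with the projections to $X$.
\end{lemma}

\begin{proof}
Up to smooth isomorphism $P$ does not depend on the Hermitian metrics, so we may use the standard metrics on $W$, $L$ and $T_j$. Write $S(\cdot)$ for the unit circle bundle. The kernel of $K\to\Un(1)^{m+1}$ is $\SU(N+m)$. Thus $P$ is a principal $\SU(N+m)$-bundle over
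\[
S(L)\times\prod_jS(T_j')=S(L)\times\SO(3)^m .
\]
Let $M$ be its pullback to the smooth finite cover $\Sigma\times\SU(2)^m$. There the bundles $T_j$ are trivialized, and $M$ is the special unitary frame bundle of $W\oplus\CC^m$. The bundle $W$, with its trivialized determinant, is pulled back from $S^{2N+1}$ by the map
\[
\Sigma\to S(L)\cong S(L^{-1})\to S^{2N+1}
\]
covering $\Phi$. This map is not surjective, hence it is null-homotopic. So $M$ is the trivial bundle $\Sigma\times\SU(2)^m\times\SU(N+m)=\Sigma\times G_n$.
\end{proof}

\subsection{Holonomy}

\begin{prop}\label{p:hol}
For small $\tau>0$ the Bismut holonomy algebra of $M$ is $\mathfrak{su}(n+m)$, and $(g,H)$ does not split as a product on the universal cover.
\end{prop}

\begin{proof}
Since $X$ is Fano, the semipositive form $\rho(\omega_0^n)$ is positive at some regular point $x\in X$. By Proposition \ref{p:limit}, the forms $\vartheta_{ja}$ span $\Lambda^{1,0}_xX$ when $\tau=0$, and so also when $\tau$ is small. Fix a point of $M$ over $x$, with holonomy algebra $\mathfrak h$. As $\rho_B=0$, we have $\mathfrak h\subset\mathfrak{su}(n+m)$.

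Because $N>n$, Lemma \ref{l:hol} applies to $\mathfrak{su}(N+m)\subset\mathfrak k$. Identify complex $(1,1)$-forms on $Y$ with $\mathfrak{gl}(n+m,\CC)$. Then $\mathfrak h_\CC$ contains all off-diagonal entries of $\Theta_E$. By Lemma \ref{l:curv} it contains the following forms and their conjugates:
\[
\zeta_j\wedge\bar\zeta_l\quad\text{for }j\neq l\text{ with }\varphi_j^*\varphi_l\neq0,\qquad\quad\vartheta_{ja}\wedge\bar\zeta_j\quad\text{for all }j,a .
\]
By Lemma \ref{l:balanced}-(1), the graph joining $j$ to $l$ whenever $\varphi_j^*\varphi_l\neq0$ is connected. So the first family generates $\mathfrak{sl}(m,\CC)$. Bracketing this with the second family gives $\vartheta_{ja}\wedge\bar\zeta_l$ and its conjugate for all $j,a,l$. These span the two off-diagonal blocks of $\mathfrak{gl}(\CC^n\oplus\CC^m)$, which generate $\mathfrak{sl}(n+m,\CC)$.

Now suppose that $(g,H)$ splits. The tangent spaces of the factors are $\mathfrak h$-invariant, and $\mathfrak h$ acts irreducibly on $TY$ and trivially on $\mathfrak k$. So one factor is tangent to a subspace $\mathfrak a\subset\mathfrak k$ at our point, and the other to $TY\oplus\mathfrak a^\perp$. As $H$ has no mixed components, \eqref{eq:H} shows that $\mathfrak a$ is an ideal and that $F_\alpha=0$ for all $\alpha\in\mathfrak a$. This ideal cannot contain $\mathfrak{su}(N+m)$, since $\Theta_E$ has nonzero off-diagonal entries. Hence it is central. For a nonzero central $\alpha$, the form $\IP{\alpha,F}$ is a nontrivial combination of $\Theta_L,\Theta_1',\dots,\Theta_m'$. These forms are pointwise independent, because $\Theta_L\neq0$ by \eqref{eq:d} and only $\Theta_j'$ involves $\sigma_j$. Thus $\mathfrak a=0$.
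\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Pull back the BHE structure $(g,J)$ from $P$ to $M$, and set $(g_\tau,J_\tau)=(\tau g,J)$. It is not K\"ahler, by \eqref{eq:H}. Item (1) holds by construction, where $\omega_\tau$ is the metric of Proposition \ref{p:exist}. Item (2) is Proposition \ref{p:hol}. The restriction of $g$ to a fibre of $\pi$ is determined by $q$ and the values of $h,v,u$, all of which converge as $\tau\to0$. So the fibres have diameter $O(\sqrt\tau)$ for $g_\tau$. Item (3) now follows from Propositions \ref{p:limit} and \ref{p:exist}, after a constant rescaling which undoes the normalization of $\omega_0$.
\end{proof}

\begin{rmk}\label{r:fibre}
Take $X$ to be a single point of $\mathcal U$, put $\tau=0$, and omit \eqref{eq:d}--\eqref{eq:f}. The proof of Proposition \ref{p:reduce} applies to the balanced data, with $\omega_Y=\nu_0^{-1}\sum\sigma_j$ and $f$ constant. This gives a BHE structure with constant soliton potential on $S^1\times G_n$. The proof of Proposition \ref{p:hol} shows that its Bismut holonomy algebra is $\mathfrak{su}(m)$.
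\end{rmk}

\section{Proofs of Theorem \ref{t:dense} and Corollary \ref{c:main}}

\subsection{Prescribing the limit}

The limit in Theorem \ref{t:main} depends on $\Phi$ through \eqref{eq:yau}. We show that these limits are dense, even though the target $\PP^n$ of $\Phi$ is fixed.

\begin{lemma}\label{l:approx}
Let $X$ be smooth and let $\omega$ be a K\"ahler metric with $\rho(\omega^n)>0$. For large $k$ there are holomorphic maps $\Phi_k:X\to\PP^n$ with $\Phi_k^*\mathcal O(1)=L_0^k$, such that the K\"ahler metrics $\omega_k\in[\omega]$ with Ricci form $\frac\iota k\Phi_k^*\chi$ converge uniformly to $\omega$.
\end{lemma}

\begin{proof}
Give $L_0$ a metric with curvature $\Theta=\iota^{-1}\rho(\omega^n)>0$. By the Bergman kernel expansion \cite{Tian,Zelditch}, there are bases $\{S_a\}$ of $H^0(X,L_0^k)$ such that $\sum_a|S_a|^2\to1$ in $C^2$ as $k\to\infty$. The Bochner formula then gives $\sum_a|\nabla S_a|^2\leq Ck$.

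Let $\mathbf s=(s_0,\dots,s_n)$, where $s_l=\sum_ac_{la}S_a$ and the $c_{la}$ are independent standard complex Gaussians. Almost surely $\mathbf s$ has no zeros. At each point, $\mathbf s$ is an isotropic Gaussian vector in $\CC^{n+1}$ whose components have variance close to $1$. So the expectation of $|\mathbf s|^{-t}$ is uniformly bounded for each $0<t<2n+2$, as are all moments of $\log|\mathbf s|$. Also $\nabla\mathbf s$ is Gaussian, so the expectation of $|\nabla\mathbf s|^t$ is at most $C_tk^{t/2}$ for every $t>0$. By H\"older's inequality and Fubini's theorem there is therefore a nowhere vanishing $\mathbf s$ with
\begin{equation}\label{eq:random}
\big\|\log|\mathbf s|\big\|_{L^{2n+1}}+\big\|\,|\nabla\mathbf s|/|\mathbf s|\,\big\|_{L^{2n+1}}\leq C\sqrt k .
\end{equation}

Put $\Phi_k=[\mathbf s]$, so that $|d\Phi_k|\leq C|\nabla\mathbf s|/|\mathbf s|$. On $\PP^n$ we have $\chi=\omega_{FS}+\ddb w$ for a fixed smooth function $w$, where $\omega_{FS}$ is the standard curvature form of $\mathcal O(1)$. Since $\Phi_k^*\omega_{FS}=k\Theta+\ddb\log|\mathbf s|^2$, we get
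\[
\tfrac\iota k\Phi_k^*\chi=\rho(\omega^n)+\ddb w_k,\qquad w_k=\tfrac\iota k\big(\log|\mathbf s|^2+w\circ\Phi_k\big).
\]
By \eqref{eq:random}, $w_k$ and $dw_k$ are $O(k^{-1/2})$ in $L^{2n+1}$. Hence $w_k\to0$ in $C^{0,\delta}$ for $\delta=1/(2n+1)$. The metric $\omega_k$ solves $\omega_k^n=c_ke^{-w_k}\omega^n$, with constants $c_k\to1$. By the inverse function theorem for the Monge-Amp\`ere operator $C^{2,\delta}\to C^{0,\delta}$ at $\omega$, and the uniqueness of solutions, $\omega_k\to\omega$ in $C^{0,\delta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dense}]
Apply the construction of \S\ref{s:proof} to $\Phi_k$ and the class $[\omega]$. For every large $k$ we obtain BHE structures on the same manifold $\Sigma\times G_n$, and they collapse to $(X,\omega_k)$ as $\tau\to0$. By Proposition \ref{p:reduce}, the measure $\pi_*(e^{-f}dV_g)$ is a constant multiple of $b\,\omega_\tau^n$, and $b$ tends uniformly to a positive constant. So the convergence holds in the measured Gromov-Hausdorff sense. Lemma \ref{l:approx} and a diagonal argument finish the proof.
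\end{proof}

\subsection{Proof of Corollary \ref{c:main}}

\begin{proof}
(1) If $c_1(X)>0$ we use Theorem \ref{t:main}, and if $c_1(X)=0$ then $X$ itself is BHE by Yau's theorem. For the converse we recall from \cite{GJS} that the cotangent bundle of a BHE manifold $M$ is a holomorphic subbundle of a Hermitian holomorphic bundle with $\Lambda_\omega\Theta=0$. If $M$ is compact and connected, the Bochner formula and the maximum principle then show that a nonzero holomorphic covariant tensor on $M$ has no zeros. If $c_1(X)<0$, there is a nonzero pluricanonical form on $X$ with a zero. Its pullback by a holomorphic surjection $M\to X$ gives a contradiction.

(2) Take $\Sigma$ simply connected, so that $M$ is simply connected. The quotient of $P$ by a maximal torus of $K$ is the bundle $\mathrm{Fl}(E)$ of complete flags in $E$. We choose the positive roots defining $J_{\mathfrak k}$ so that they induce the standard complex structure on the flag manifold. Since $A$ is a Chern connection, $M\to\mathrm{Fl}(E)$ is then a holomorphic submersion. Its fibres are connected because $\mathrm{Fl}(E)$ is simply connected, and so they are complex tori.

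Each of these tori lies in a fibre $S^1\times G_n$ of $\pi$, and $H^2(S^1\times G_n,\RR)=0$. So the class of any divisor of $M$ restricts to zero on each torus. As tori are K\"ahler, an effective divisor either contains a given torus or is disjoint from it. A meromorphic function on $M$ is therefore constant on every torus not contained in its polar divisor. Using local holomorphic sections, we see that it descends to a meromorphic function on $\mathrm{Fl}(E)$. Finally, $E$ is algebraic and hence Zariski locally trivial. So $\mathrm{Fl}(E)$ is birational to the product of $X$ with a projective space.

(3) The quotient of $\Sigma$ by the weighted circle action is a projective orbifold $X$, and $\Sigma$ is the circle bundle of $\mathcal O_X(1)$. By adjunction $K_X^{-1}=\mathcal O_X(\iota)$, where $\iota>0$ is the sum of the weights minus the degree. So Theorem \ref{t:main} applies. The link of $z_0^2+z_1^2+z_2^{l+1}+z_3^{l+1}$ satisfies the hypothesis, and it is diffeomorphic to $\#l(S^2\times S^3)$ (see \cite{BG}).
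\end{proof}

\end{document}
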